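\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem*{result}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\step}[2]{\smallbreak\noindent\textbf{Step #1: #2.}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb C\mathrm P}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\sym}{sym}

\begin{document}
\title[Rigidity of asymptotically hyperbolic Einstein--Weyl spaces]
{Twists, monopoles and the rigidity of\\ asymptotically hyperbolic
Einstein--Weyl spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove LeBrun's conjecture that a globally asymptotically hyperbolic
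Einstein--Weyl $3$-manifold is hyperbolic. More generally, in every dimension
$n\geq3$, a conformally compact Einstein--Weyl connection is the Levi-Civita
connection of an Einstein metric.

We deduce that a compact self-dual $4$-manifold with a semi-free circle action
is either conformally flat or given by LeBrun's hyperbolic ansatz, with no
hypothesis on its topology or scalar curvature. The proof uses a global change of monopole, which resembles the
freedom to change the twist in the quaternionic Feix--Kaledin construction of
A.~Bor\'owka and D.~Calderbank~\cite{BC}.
\end{abstract}
\maketitle

\section*{Introduction}

By work of N.~Hitchin~\cite{Hit} and of P.~Jones and K.~P.~Tod~\cite{JT}, a
self-dual $4$-manifold with a circle action is described, away from the fixed
points, by an Einstein--Weyl $3$-manifold and a solution of a linear monopole
equation on it. C.~LeBrun~\cite{Le1} took the $3$-manifold to be hyperbolic
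space, and so found explicit self-dual metrics on the connected sums $k\CP^2$.
His ansatz applies equally to other hyperbolic $3$-manifolds with compact
conformal boundary~\cite{Le2,Le3}. In each case the boundary becomes a surface
of fixed points.

In 1993, LeBrun~\cite{Le3} studied the converse. He showed that a fixed surface
always gives an \emph{asymptotically hyperbolic} end of the Einstein--Weyl
quotient, and he recovered his ansatz for semi-free actions under additional
positivity hypotheses on the $4$-manifold, such as a definite intersection form.
He asked whether every globally asymptotically hyperbolic Einstein--Weyl
manifold is hyperbolic. Following A.~Bor\'owka~\cite{Bor}, we call the
affirmative answer \emph{LeBrun's conjecture}. It cannot be proved locally: she
constructed an asymptotically hyperbolic end from any real-analytic conformal
Cartan connection on a surface, leaving the global question open.

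Here we prove the conjecture and its analogue in all higher dimensions
(Theorem~\ref{thm:main}). We then classify compact self-dual manifolds with
semi-free circle actions having a fixed point (Theorem~\ref{thm:class}). The
method has a local analogue in work of Bor\'owka and Calderbank~\cite{BC}. They separate the
data along a fixed surface into a projective-geometric structure, which
determines the Einstein--Weyl quotient, and a \emph{twist}, which does not
affect it. We look for a monopole which extends over the whole quotient without
singularities. It need not have integral degree, so there may be no
corresponding $4$-manifold, but the signature formula of that $4$-manifold
survives as an identity on the quotient.

Several ingredients are due to others. A nonsingular monopole is a Gauduchon
gauge~\cite{Gau}. The divergence identity we integrate is the one behind Tod's
theorem~\cite{Tod,PT} that this gauge yields a Killing field on a closed
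Einstein--Weyl manifold. As we recall it, the device of changing the monopole to
reach signature zero already occurs in~\cite{Le3}. What we add is the
existence of the gauge on an open manifold, the evaluation of the terms at
infinity, and a sign argument which excludes isolated fixed points of the wrong
orientation.

Section~\ref{s:over} motivates and states the results.
Section~\ref{s:bg} collects background, Section~\ref{s:detail} contains the
details of the proofs, and Section~\ref{s:app} gives applications.

\section{Motivation and overview of the proof}\label{s:over}

\subsection{Einstein--Weyl manifolds and their ends}

Throughout, $B$ is a connected manifold of dimension $n\geq3$, metrics are
smooth and positive definite, and $m:=n-2$. A metric $h$, with Levi-Civita
connection $\nabla$, and a $1$-form $\omega$ define a \emph{Weyl connection}
\[
D_XY=\nabla_XY+\omega(X)Y+\omega(Y)X-h(X,Y)\,\omega^\sharp .
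\]
The pair $(e^{2f}h,\omega-df)$ defines the same connection, and we call this a
change of \emph{gauge}. Put $\sigma:=\sym\nabla\omega$ and
$\dv\omega:=\operatorname{tr}_h\sigma$. The structure is \emph{Einstein--Weyl}
if the symmetrized Ricci tensor of $D$ is $s\,h$ for a function $s$, that is,
\begin{equation}\label{eq:EW}
\Ric^h=m(\sigma-\omega\otimes\omega)+\Lambda h,\qquad
\Lambda=s+\dv\omega+m|\omega|^2 .
\end{equation}
A change of gauge replaces $s$ by $e^{-2f}s$.

\begin{defn}\label{d:ends}
An end of $B$ is \emph{asymptotically hyperbolic} if it has the form
$S\times(0,t_0)$, with $S$ closed and connected, and in some gauge $t^2h$ and
$\omega$ extend to a smooth metric and a smooth $1$-form on $S\times[0,t_0)$.
Here $t$ is the second coordinate.

For $n=3$, an end is \emph{asymptotically Euclidean} if it has the form
$\{r>r_0\}\subset\R^3$, and in some gauge
$\partial^j(h-h_{\R^3})=O(r^{-1-j})$ and $\partial^j\omega=O(r^{-2-j})$ for all
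$j\geq0$.

We say $B$ is \emph{admissible} if it is the union of a compact set and
finitely many, and at least one, such ends. It is \emph{globally
asymptotically hyperbolic}, or \emph{conformally compact}, if all its ends are
of the first kind.
\end{defn}

For brevity we speak of hyperbolic and Euclidean ends. We do not assume that
$\omega$ vanishes at $t=0$, nor do we normalize $|dt|$ there.

\subsection{The model examples and the hyperbolic ansatz}\label{s:model}

Let $M$ be an oriented conformal $4$-manifold with a free conformal action of
$S^1=\R/2\pi\mathbb Z$, generated by $K$. Let $\theta$ be the $1$-form with
$\theta(K)=1$ and kernel $K^\perp$. Each metric $h$ in the conformal class of
$B=M/S^1$ determines a function $V>0$ such that $V^2h+\theta^2$ represents the
conformal structure of $M$. It then determines a $1$-form $\omega$ by
\begin{equation}\label{eq:JT}
d\theta=*_h(dV-V\omega).
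\end{equation}
Different choices of $h$ give gauges for the same Weyl structure.

\begin{result}[Jones--Tod~\cite{JT}]
With the appropriate convention for orienting $B$, the manifold $M$ is
self-dual $(W^-=0)$ if and only if $(h,\omega)$ is Einstein--Weyl.
\end{result}

The convention is fixed by the flat model $M=\C^2\setminus0$, with its complex
orientation and the scalar circle action. For this model $B=\R^3\setminus0$,
with $h$ flat, $\omega=0$, $r=|z|^2/2$ and $V=1/2r$.

A circle action is \emph{semi-free} if it is nontrivial and free away from its
fixed points. At an isolated fixed point it is then modelled on the scalar
action on $\C^2$. We call the point \emph{positive} if the complex orientation
agrees with that of $M$, and \emph{negative} otherwise.

Now let $(B,h)$ be an oriented conformally compact hyperbolic $3$-manifold, and
let $p_1,\dots,p_k\in B$ be distinct, with $k\geq0$. Let $G_p$ be the Green
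function which tends to $0$ at infinity and is asymptotic to
$1/(2\operatorname{dist}(p,\cdot))$ at $p$. Set
\begin{equation}\label{eq:ansatz}
V=1+G_{p_1}+\dots+G_{p_k}.
\end{equation}
Given a circle bundle over $B\setminus\{p_1,\dots,p_k\}$ with a connection
$\theta$ of curvature $*dV$, the conformal class of $V^2h+\theta^2$ extends
smoothly to a compact self-dual manifold, obtained by adding a point over each
$p_i$ and a copy of the conformal boundary of $B$~\cite{Le1,Le2,Le3}. This is
the \emph{hyperbolic ansatz}. For $B=\mathcal H^3$ it gives the \emph{LeBrun
metrics} on $k\CP^2$, including the round $S^4$ for $k=0$.

\subsection{Fixed surfaces and the twist}

In dimension four, the quaternionic Feix--Kaledin construction~\cite{BC} builds
a neighbourhood of a fixed surface $S$ from a M\"obius structure on $S$ and a
line bundle with connection, the twist. Changing the twist changes the normal
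bundle of $S$ and the function $V$, but leaves the Einstein--Weyl quotient
unchanged.

To study the quotient globally, we work with $V$. In any dimension, a \emph{monopole} is a
positive solution of
\begin{equation}\label{eq:mono}
LV:=\dv(dV-mV\omega)=0 .
\end{equation}
For $n=3$ this is the integrability condition for~\eqref{eq:JT}. The
\emph{flux} of $V$ through an end $e$ is
\[
\Phi_e(V):=\int_\Sigma(dV-mV\omega)(\nu),
\]
where $\Sigma$ is any cross-section of $e$ and $\nu$ is its unit normal pointing
to infinity. When $V$ comes from a $4$-manifold, $-\Phi_e/2\pi$ is the degree of
the normal bundle of the fixed surface. Thus the flux measures the twist, and
it makes sense whether or not it is integral.

For a monopole defined on all of an admissible $B$, Stokes' theorem gives
\begin{equation}\label{eq:total}
\textstyle\sum_e\Phi_e(V)=0 .
\end{equation}
A compact $4$-manifold built from such a monopole, with only surfaces of fixed
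points, would have signature zero, and so be conformally flat. The proof below
carries out this argument on $B$ alone.

\subsection{The rigidity theorem}

Let $B$ be an admissible Einstein--Weyl manifold. There are four steps.

\step1{Normalization} On each hyperbolic end we pass to the gauge with
$s=-(n-1)$. In this gauge $\omega$ decays rapidly.

\step2{Changing the monopole} We construct a monopole $V$ on all of $B$ with a
prescribed limit at each end. The operator $L$ need not obey the maximum
principle, so we use the sign of the flux in its place.

\step3{The signature identity} In the gauge $\tilde h=V^{2/m}h$, the integral
of $|\tilde\sigma|^2$ is a negative multiple of the total flux through the
hyperbolic ends. If ends of both kinds occurred, we could make this flux
positive. Hence they do not, and the flux is zero.

\step4{Vanishing} Now $\tilde\omega$ is dual to a Killing field. It tends to
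zero at infinity, which forces it to vanish.

\begin{thm}\label{thm:main}
Let $(B,D)$ be an admissible Einstein--Weyl manifold of dimension $n\geq3$.
Then either $(B,D)$ is flat $\R^3$, or every end is hyperbolic and $D$ is the
Levi-Civita connection of a conformally compact metric $\tilde h$ with
$\Ric^{\tilde h}=-(n-1)\tilde h$.

In particular, every globally asymptotically hyperbolic Einstein--Weyl
$3$-manifold is hyperbolic.
\end{thm}

\begin{proof}
Normalize the hyperbolic ends by Proposition~\ref{p:decay}.
\begin{itemize}
\item By Proposition~\ref{p:exist}, there is a monopole $V$ tending to $1$ at
every end. Let $(\tilde h,\tilde\omega)$ be the gauge with $\tilde h=V^{2/m}h$.
\item By Corollary~\ref{c:mixed}, all ends are of the same kind. Hence
$\tilde\sigma=0$ by Proposition~\ref{p:integral} and~\eqref{eq:total}.
\item By Lemma~\ref{l:killing}, $\tilde\omega=0$.
\end{itemize}
Thus $D$ is the Levi-Civita connection of the complete metric $\tilde h$, and
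$\Ric^{\tilde h}=\tilde s\tilde h$. The function $\tilde s=V^{-2/m}s$ is
constant by Schur's lemma.

If the ends are hyperbolic, then $\tilde s=-(n-1)$. So $V=1$ and $\tilde h=h$
near infinity, and $\tilde h$ is conformally compact. If the ends are
Euclidean, then $\tilde s=0$. So $\tilde h$ is a complete flat metric on a
$3$-manifold with cubic volume growth, and $B=\R^3$.
\end{proof}

Euclidean ends are included because they are the quotients of negative fixed
points. This leads to the following classification, proved
in~\S\ref{s:class}.

\begin{thm}\label{thm:class}
Let $M$ be a compact connected self-dual $4$-manifold with a semi-free conformal
circle action. Then exactly one of the following holds\textup:
\begin{enumerate}
\item the action is free, and $M$ is conformally flat\textup;
\item $M$ is the round $S^4=\C^2\cup\{\infty\}$ with the scalar action\textup;
\item $M$ is obtained by the hyperbolic ansatz from a conformally compact
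hyperbolic $3$-manifold.
\end{enumerate}
\end{thm}

\section{Background on Einstein--Weyl geometry}\label{s:bg}

\subsection{The Bianchi identity}

The next two formulae are known (see~\cite{Cal,PT,Tod}); we derive them to fix
signs. We identify vectors and $1$-forms using $h$, and write $F=d\omega$,
$(\dv F)_j=\nabla^iF_{ij}$ and $(\iota_\omega F)_j=\omega^iF_{ij}$.

\begin{lemma}\label{l:bianchi}
On an Einstein--Weyl manifold, in any gauge,
\begin{equation}\label{eq:faraday}
ds-2s\omega=\dv F+(n-4)\,\iota_\omega F .
\end{equation}
In a gauge with $\dv\omega=0$,
\begin{equation}\label{eq:tod}
|\sigma|^2=\dv\bigl(\sigma(\omega)-\tfrac12\Lambda\omega\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Note that $\iota_\omega F=\nabla_\omega\omega-\frac12d|\omega|^2$ and
$2\sigma(\omega)=\iota_\omega F+d|\omega|^2$. Substituting~\eqref{eq:EW} into
$2\dv\Ric^h=d\scal^h$ and dividing by $m$ gives
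\begin{equation}\label{eq:b1}
2\dv\sigma=2(\dv\omega)\omega+2\iota_\omega F+d\dv\omega+d\Lambda .
\end{equation}
On the other hand, the Ricci identity and~\eqref{eq:EW} give
\begin{align*}
2\dv\sigma&=\dv F+2\,d\dv\omega+2\Ric^h(\omega)\\
&=\dv F+2\,d\dv\omega+m(\iota_\omega F+d|\omega|^2)+2(s+\dv\omega)\omega .
\end{align*}
Comparing the two expressions yields~\eqref{eq:faraday}. If $\dv\omega=0$,
then~\eqref{eq:b1} gives
$2\langle\dv\sigma,\omega\rangle=\langle d\Lambda,\omega\rangle
=\dv(\Lambda\omega)$. Since
$\dv(\sigma(\omega))=\langle\dv\sigma,\omega\rangle+|\sigma|^2$, we
obtain~\eqref{eq:tod}.
\end{proof}

\subsection{Minitwistor spaces}\label{s:mini}

Let $T$ be a complex surface with an antiholomorphic involution. Consider the
invariant rational curves in $T$ with normal bundle $\cO(2)$ on which the
involution has no fixed points. Hitchin~\cite{Hit} showed that they form an
Einstein--Weyl $3$-manifold, whose tangent space at a curve consists of the real
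sections of its normal bundle.

Let $Z$ be the twistor space~\cite{AHS} of a self-dual manifold $M$, that is,
the sphere bundle of anti-self-dual $2$-forms. A circle action on $M$ lifts to a
holomorphic action on $Z$. If the action is free and $T$ is a local quotient of
$Z$ by the resulting holomorphic vector field, then twistor lines project to
curves as above, and Hitchin's structure is the one defined
by~\eqref{eq:JT}; see~\cite{JT}. We need this description only in
Lemma~\ref{l:pos}.

\section{Details of the proofs}\label{s:detail}

\subsection{Decay at a hyperbolic end}

\begin{prop}\label{p:decay}
On a hyperbolic end there is a change of gauge, smooth up to $t=0$, after which
$s=-(n-1)$ for small $t$. In this gauge $|dt|_{t^2h}=1$ at $t=0$, and
$t^{1-n}\omega$ is smooth up to $t=0$. Hence $|\nabla^j\omega|_h=O(t^n)$ for
all $j\geq0$.
\end{prop}

\begin{proof}
Let $\hat h=t^2h$. The functions $\scal^h$, $\dv\omega$ and $|\omega|_h^2$ are
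smooth up to $t=0$, with boundary values $-n(n-1)|dt|^2_{\hat h}$, $0$ and $0$.
By the trace of~\eqref{eq:EW}, $s$ is smooth up to $t=0$, with boundary value
$-(n-1)|dt|^2_{\hat h}<0$. So we may change gauge by a factor $e^{2f}$ equal to
$-s/(n-1)$ for small $t$. Afterwards $|dt|_{\hat h}=1$ at $t=0$.

Let $N$ be the $\hat h$-gradient of $t$. With all contractions taken using
$\hat h$, equation~\eqref{eq:faraday} now reads
\[
2(n-1)\omega=t^2\dv_{\hat h}F+(n-4)\bigl(t^2\iota_\omega F-t\,\iota_NF\bigr).
\]
Suppose $\omega=t^q\alpha$, with $q\geq0$ an integer and $\alpha$ smooth up to
$t=0$. Then $F=qt^{q-1}dt\wedge\alpha+t^qd\alpha$. Dividing the equation by
$t^q$ and setting $t=0$, we find
\[
2(n-1)\alpha=q(q-n+3)\bigl(\alpha-\alpha(N)\,dt\bigr).
\]
Evaluation on $N$ gives $\alpha(N)=0$, and then $(q+2)(q-n+1)\alpha=0$ at $t=0$.
So if $q<n-1$, then $\alpha$ is divisible by $t$. Induction from $q=0$ proves
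that $t^{1-n}\omega$ is smooth. The last assertion follows because a $1$-form
smooth up to $t=0$, and each of its $\nabla$-derivatives, has $h$-norm $O(t)$.
\end{proof}

\subsection{Monopoles with prescribed limits}

Fix a gauge on the admissible manifold $B$ which is as in
Proposition~\ref{p:decay} on hyperbolic ends and as in Definition~\ref{d:ends}
on Euclidean ends. Define a weight $\rho$ and a length scale $\ell$ by
\begin{align*}
\rho&=t^{3(n-1)/4},&\ell&=1&&\text{on hyperbolic ends},\\
\rho&=r^{-3/4},&\ell&=r&&\text{on Euclidean ends}.
\end{align*}
With $\Delta=\dv d$, the formal adjoint of $L$ is
$L^*u=\Delta u+m\langle\omega,du\rangle$, and
\begin{equation}\label{eq:green}
\dv\bigl(V\,du-u(dV-mV\omega)\bigr)=V\,L^*u-u\,LV .
\end{equation}

We have $\Delta t^\delta=(\delta(\delta-n+1)+O(t))\,t^\delta$ on a hyperbolic
end, and $\Delta r^{-3/4}=(-\frac3{16}+O(r^{-1}))\,r^{-11/4}$ on a Euclidean
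end. Also $L1=-m\dv\omega$ is $O(t^n)$ or $O(r^{-3})$ respectively. Hence there
is $\eps_0\in(0,1)$ such that
\begin{equation}\label{eq:barrier}
L\rho<-|L1|\quad\text{and}\quad L^*\rho<0\qquad\text{on }\{\rho\leq\eps_0\}.
\end{equation}
The exponents were also chosen so that
\begin{equation}\label{eq:area}
\int_{\{\rho=\eps\}}\rho^2/\ell\longrightarrow0\qquad\text{as }\eps\to0 .
\end{equation}
Indeed this integral is $O(t^{(n-1)/2})$ or $O(r^{-1/2})$.

Suppose that $LV=0$ and $V=a+O(\rho)$ on an end, with $a$ constant. Then
$L(V-a)=am\dv\omega$. Balls whose radius is a small fixed multiple of $\ell$
have uniformly bounded geometry after rescaling by $\ell$, and $\rho$ varies on
them by a bounded factor. So the interior Schauder estimates~\cite{GT} give
\begin{equation}\label{eq:schauder}
|\nabla V|=O(\rho/\ell),\qquad|\nabla^2V|=O(\rho/\ell^2).
\end{equation}

\begin{lemma}\label{l:flux}
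If $V$ is a monopole on an end $e$ and $V=O(\rho)$ there, then $\Phi_e(V)<0$.
\end{lemma}

\begin{proof}
Fix a small $\eps\leq\eps_0$. Integrate~\eqref{eq:green}, with $u=\rho$, over
$e\cap\{\eps'\leq\rho\leq\eps\}$. The boundary term at $\rho=\eps'$ tends to
zero with $\eps'$, by~\eqref{eq:area} and~\eqref{eq:schauder}. What remains is
\[
\eps\,\Phi_e(V)+\int_{e\cap\{\rho=\eps\}}V|d\rho|
=\int_{e\cap\{\rho\leq\eps\}}V\,L^*\rho ,
\]
and the right hand side is negative by~\eqref{eq:barrier}.
\end{proof}

\begin{prop}\label{p:exist}
Given constants $a_e\geq0$, one for each end and not all zero, there is a
monopole $V$ on $B$ with $V=a_e+O(\rho)$ on each end $e$.
\end{prop}

\begin{proof}
Take a sequence $\eps_j$ decreasing to $0$ from $\eps_0$, and let $B_j$ be the
compact manifold $B\setminus\{\rho<\eps_j\}$. Since $L^*$ has no term of order
zero, it obeys the maximum principle, and its Dirichlet problem on $B_j$ is
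uniquely solvable. By the Fredholm alternative the same is true for $L$. Let
$V_j$ solve $LV_j=0$ on $B_j$ with boundary values $a_e$.

We first show that $V_j\geq0$. Given a smooth function $\chi\geq0$, solve
$L^*u=-\chi$ with $u=0$ on $\partial B_j$. Then $u\geq0$, so
$\partial_\nu u\leq0$ on $\partial B_j$. By~\eqref{eq:green},
$\int_{B_j}\chi V_j=-\int_{\partial B_j}V_j\,\partial_\nu u\geq0$, as required.

Next, the comparison principle holds for $L$ on $\{\eps_j\leq\rho\leq\eps_0\}$.
Indeed, suppose $Lw\leq0$, and $w/\rho$ has a negative interior minimum $-c$.
Then $w+c\rho$ has an interior minimum with value zero, although
$L(w+c\rho)<0$. This is impossible.

Let $\mu_j=\max_{B_0}V_j$ and $A_j=(\mu_j+\max_ea_e)/\eps_0$.
By~\eqref{eq:barrier}, comparison applies to $w=A_j\rho\pm(V_j-a_e)$ and gives
\begin{equation}\label{eq:bound}
|V_j-a_e|\leq A_j\rho\qquad\text{on }e\cap\{\eps_j\leq\rho\leq\eps_0\}.
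\end{equation}

Suppose that $\mu_j\to\infty$ along a subsequence. By~\eqref{eq:bound} and
interior estimates, a further subsequence of $V_j/\mu_j$ converges to a solution
$W\geq0$ of $LW=0$ on $B$, with $\max_{B_0}W=1$ and $W=O(\rho)$ on every end.
By the Harnack inequality $W>0$. Lemma~\ref{l:flux} shows that every flux of $W$
is negative, contradicting~\eqref{eq:total}.

So $\mu_j$ is bounded, and a subsequence of $V_j$ converges to a solution
$V\geq0$ with $V=a_e+O(\rho)$. It is not identically zero, hence is positive.
\end{proof}

\subsection{The signature identity}

In this subsection $V$ is a monopole on $B$ with $V=a_e+O(\rho)$, where $a_e=1$
on each hyperbolic end and $a_e>0$ on each Euclidean end. Tildes refer to the
gauge
\[
\tilde h=V^{2/m}h,\qquad\tilde\omega=\omega-\frac{dV}{mV}.
\]
The metric $\tilde h$ is uniformly equivalent to $h$, and hence complete.

\begin{prop}\label{p:integral}
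With these assumptions,
\[
\int_B|\tilde\sigma|^2\,\mathrm{vol}_{\tilde h}
=-\frac{n-1}{2m}\sum_{e\ \mathrm{hyperbolic}}\Phi_e(V).
\]
\end{prop}

\begin{proof}
For any local orientation,
$*_{\tilde h}\tilde\omega=V*_h\tilde\omega=-\frac1m*_h(dV-mV\omega)$. Hence
$\tilde\omega$ is divergence-free for $\tilde h$, and its $\tilde h$-flux
through an end $e$ is $-\Phi_e(V)/m$. We may therefore
integrate~\eqref{eq:tod} in this gauge over $B\setminus\{\rho<\eps\}$. It
remains to find the limit, as $\eps\to0$, of the flux of
\[
\tilde\sigma(\tilde\omega)-\tfrac12\tilde\Lambda\tilde\omega,
\qquad\text{where}\quad\tilde\Lambda=V^{-2/m}s+m|\tilde\omega|^2 .
\]

On a hyperbolic end, Proposition~\ref{p:decay} and~\eqref{eq:schauder} show
that $\tilde\omega$, $\tilde\sigma$ and $\tilde\Lambda+n-1$ are all $O(\rho)$.
So the displayed field is $\frac{n-1}2\tilde\omega+O(\rho^2)$.
By~\eqref{eq:area}, its flux tends to $-\frac{n-1}{2m}\Phi_e(V)$.

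On a Euclidean end, $s=O(r^{-3})$ by~\eqref{eq:EW}. Thus
$\tilde\omega=O(r^{-7/4})$, $\tilde\sigma=O(r^{-11/4})$ and
$\tilde\Lambda=O(r^{-3})$. The cross-sections have area $O(r^2)$, so the flux
tends to zero.
\end{proof}

\begin{cor}\label{c:mixed}
An admissible Einstein--Weyl manifold cannot have ends of both kinds.
\end{cor}

\begin{proof}
Suppose it does. By Proposition~\ref{p:exist}, there is a monopole $V_0$ with
limits $1$ on the hyperbolic ends and $0$ on the Euclidean ends, and a monopole
$V_1$ with these limits interchanged. By Lemma~\ref{l:flux}, the flux of $V_0$
through each Euclidean end is negative. By~\eqref{eq:total}, its total flux
through the hyperbolic ends is positive. The same holds for $V=V_0+aV_1$ when
$a>0$ is small, contradicting Proposition~\ref{p:integral}.
\end{proof}

\begin{lemma}\label{l:killing}
If $\tilde\sigma=0$, then $\tilde\omega=0$.
\end{lemma}

\begin{proof}
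Choose an end. Let $\psi=1/t$ if it is hyperbolic and $\psi=r^2$ if it is
Euclidean. The $h$-Hessian of $\psi$ is $\psi\,(h+o(1))$ or $2h+o(1)$
respectively. By~\eqref{eq:schauder}, the same formulae hold for its
$\tilde h$-Hessian. So $\psi$ is strictly convex on some region
$U=\{\psi>c\}$.

Let $\gamma$ be a unit speed $\tilde h$-geodesic starting at $x\in U$ with
$d\psi(\dot\gamma(0))>0$. By convexity, $\gamma$ stays in $U$ and
$\psi\circ\gamma\to\infty$. Since $\tilde\sigma=0$, the function
$\tilde\omega(\dot\gamma)$ is constant. Since $|\tilde\omega|\to0$ at infinity,
this constant is zero. Thus $\tilde\omega_x$ vanishes on an open half-space of
$T_xB$, so $\tilde\omega=0$ on $U$. A Killing field on a connected manifold
which vanishes on an open set is zero.
\end{proof}

All the ingredients of Theorem~\ref{thm:main} are now established.

\subsection{Proof of Theorem~\ref{thm:class}}\label{s:class}

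Choose an invariant metric $g$ in the conformal class of $M$. The fixed set
consists of finitely many closed surfaces and isolated points. The quotient of
its complement is a connected Einstein--Weyl $3$-manifold. We examine it near
each kind of fixed component. The first two lemmas go back to
LeBrun~\cite{Le3}, and we include proofs for completeness.

\begin{lemma}\label{l:surf}
A fixed surface $S$ gives a hyperbolic end in the gauge with $V=1$. In this
gauge $|dt|_{t^2h}=1$ at $t=0$.
\end{lemma}

\begin{proof}
Use the normal exponential map to introduce coordinates
$(te^{i\varphi},y^1,y^2)$, where $t$ is the distance to $S$ and
$K=\partial_\varphi$. Invariant smooth functions are smooth functions of
$(t^2,y)$. So $|K|^2=t^2b$, with $b$ smooth and $b=1$ at $t=0$. The functions
$g(K,\partial_{y^i})$ vanish on $S$, so they are divisible by $t^2$. By the
Gauss lemma, $\partial_t$ is orthogonal to $K$ and to the $\partial_{y^i}$.

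It follows that $\theta-d\varphi$ is smooth in $(t,y)$ up to $t=0$, and that
$g_B:=g-|K|^2\theta^2$ is a smooth metric there with $|dt|=1$. The gauge with
$V=1$ is $h=|K|^{-2}g_B$. By~\eqref{eq:JT},
$\omega=-*_hd\theta=-|K|*_{g_B}d\theta$, which is smooth up to $t=0$.
\end{proof}

\begin{lemma}\label{l:pos}
The Einstein--Weyl structure extends smoothly over the image of a positive fixed
point $p$, for a suitable smooth structure on the quotient near that point.
\end{lemma}

\begin{proof}
The circle acts trivially on the anti-self-dual forms at $p$. It therefore fixes
the twistor line $Z_p$ pointwise, and acts on its normal bundle
$\cO(1)\oplus\cO(1)$ with weights $(1,-1)$. Near each point of $Z_p$ the action
is linear in suitable holomorphic coordinates $(\zeta,\xi,\eta)$, with weights
$(0,1,-1)$. The invariant holomorphic functions are the functions of
$(\zeta,\xi\eta)$. These pairs are thus charts on a germ of a smooth complex
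surface $T$ along a copy of $Z_p$, with normal bundle $\cO(2)$. The real
structure descends to $T$, and away from $Z_p$ the map $Z\to T$ is a local
quotient as in~\S\ref{s:mini}.

Let $B'$ be Hitchin's Einstein--Weyl manifold of real curves near $Z_p$ in $T$.
Projecting twistor lines gives a smooth invariant map $\pi$ from a neighbourhood
of $p$ to $B'$. Take normal coordinates $x$ at $p$. To first order, the twistor
line of $x$ is the section $(z_1+\bar z_2\zeta,\,z_2-\bar z_1\zeta)$ of the
normal bundle, where $z_1,z_2$ are linear coordinates of weights $1,-1$. The
product of its components is
\[
y(x)=z_1z_2+(|z_2|^2-|z_1|^2)\zeta-\bar z_1\bar z_2\zeta^2 ,
\]
and $y$ is the Hopf map identifying $\R^4/S^1$ with $\R^3$. Since $\pi$ is even,
$\pi(x)=y(x)+O(|x|^4)$. The induced map on $\R^3$ is therefore $y+O(|y|^2)$,
with derivative $\mathrm{id}+O(|y|)$. So it is a local $C^1$ diffeomorphism,
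smooth away from the origin. By~\S\ref{s:mini} it identifies the two
Einstein--Weyl structures there.
\end{proof}

\begin{lemma}\label{l:neg}
A negative fixed point gives a Euclidean end. In the corresponding gauge, the
function $V$ of~\eqref{eq:JT} tends to zero.
\end{lemma}

\begin{proof}
Take normal coordinates $x$, and set $x'=x/|x|^2$ and $g'=|x|^{-4}g$. In the
coordinates $x'$ we have $\partial^j(g'-g_{\R^4})=O(|x'|^{-2-j})$ for all $j$.
Inversion commutes with the action and reverses orientation. So in these
coordinates the action and the orientation are those of the flat model
of~\S\ref{s:model}.

Use the gauge with $V=|K|_{g'}^{-2}$, so that $g'=Vh+V^{-1}\theta^2$. Rescale
the annulus $R\leq|x'|\leq2R$ to unit size. There $g'$ differs from the flat
metric by $O(R^{-2})$ in every $C^j$ norm. By~\eqref{eq:JT}, the pair
$(h,\omega)$ differs from the model pair $(h_{\R^3},0)$ by the same order. A
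constant rescaling of $g'$ multiplies $h$ by a constant and does not change
$\omega$. Scaling back, with $r=|x'|^2/2$, gives the estimates of
Definition~\ref{d:ends}.
\end{proof}

Let $B$ be $M/S^1$ with the images of the fixed surfaces and the negative points
removed. Let $p_1,\dots,p_k\in B$ be the images of the positive points. By the
three lemmas, $B$ is a smooth Einstein--Weyl manifold, which is admissible
unless it is compact.

\smallbreak\noindent\emph{Suppose there is a fixed surface.} By
Theorem~\ref{thm:main}, there are no negative points, and there is a gauge in
which $\omega=0$ and $h$ is a conformally compact hyperbolic metric. In this
gauge~\eqref{eq:JT} reads $d\theta=*dV$. So $V$ is a positive harmonic function
on $B\setminus\{p_1,\dots,p_k\}$.

The gauge of Lemma~\ref{l:surf} is $V^2h$, and in it $s\to-2$ at the boundary.
Since $s=-2$ for $h$, it follows that $V\to1$ at infinity. By B\^ocher's theorem,
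$V$ differs near $p_i$ from a nonnegative multiple of $G_{p_i}$ by a smooth
function. The circle bundle over a small sphere about $p_i$ is the Hopf bundle,
so the flux of $V$ there has absolute value $2\pi$, and the multiple is $1$. The
maximum principle now gives~\eqref{eq:ansatz}.

Thus, away from the fixed sets, $M$ is equivariantly conformal to a manifold
$M'$ given by the hyperbolic ansatz. For invariant metrics $g$ and $g'$ on $M$
and $M'$, the conformal factor is $|K|_{g'}/|K|_g$. Both lengths are comparable
to $\operatorname{dist}_h(p_i,\cdot)^{1/2}$ near $p_i$, and to
$\exp(-\operatorname{dist}_h(o,\cdot))$ near infinity, where $o\in B$ is any
base point. So the factor is bounded above and below. As the fixed sets have
codimension at least two, the map extends to a bi-Lipschitz homeomorphism which
is conformal almost everywhere. Such a map is a smooth conformal
diffeomorphism~\cite{Fer}. This is case~(3).

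\smallbreak\noindent\emph{Suppose there are fixed points, all isolated.}
Stokes' theorem applied to $d\theta$ shows that there are equally many positive
and negative points. So $B$ has a Euclidean end, and $B=\R^3$ by
Theorem~\ref{thm:main}. Hence there is one point of each sign. In the flat
gauge, $V$ is harmonic and tends to zero at infinity, so the argument above gives
$V=1/(2\operatorname{dist}(p_1,\cdot))$. Thus $M$ is conformally flat and
homeomorphic to $S^4$. It is therefore the round sphere, by Kuiper's theorem,
and the action is conjugate to a linear one. This is case~(2).

\smallbreak\noindent\emph{Suppose the action is free.} Then $M$ bounds the
associated disc bundle over $B$, so its signature $\tau(M)$ is zero. Since
$12\pi^2\tau(M)=\int_M(|W^+|^2-|W^-|^2)$ and $W^-=0$, the manifold is
conformally flat. This is case~(1).\qed

\section{Examples and applications}\label{s:app}

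\subsection{Simply connected manifolds}

\begin{cor}\label{c:sc}
Let $M$ be as in Theorem~\textup{\ref{thm:class}}. If $M$ is simply connected,
or if some fixed surface is a sphere, then $M$ is $k\CP^2$ with a LeBrun metric,
for some $k\geq0$.
\end{cor}

\begin{proof}
A compact simply connected conformally flat manifold is the round sphere, so we
may assume case~(3). Write $B=\mathcal H^3/\Gamma$. If $M$ is simply connected,
then so is $M/S^1$, and $\Gamma$ is trivial. If the conformal boundary of $B$
contains a sphere, then the domain of discontinuity of $\Gamma$ has a compact
component, and so is all of $S^2$. Then $\Gamma$ is finite and acts freely on
$\mathcal H^3$, so it is again trivial.
\end{proof}

C.~Taubes~\cite{Tau} proved that, for any closed oriented $4$-manifold $X$, the
sum $X\#k\CP^2$ carries self-dual metrics when $k$ is large.
Corollary~\ref{c:sc} shows that his theorem has no equivariant version for
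circle actions. For example, $k\CP^2\#\,l\,\overline{\CP}{}^2$ has semi-free
actions, obtained by taking connected sums at points of fixed lines. If $l>0$,
no such action preserves a self-dual conformal structure, however large $k$ is.

\subsection{Twists which occur on compact manifolds}

Near a fixed surface, the M\"obius structure and the twist can be prescribed
freely~\cite{Bor,BC}. By Theorem~\ref{thm:class}, the resulting germ can lie in
a compact manifold with a semi-free action only if its Einstein--Weyl quotient
is hyperbolic. The twist is constrained as well.

\begin{cor}
Let $M$ be as in Theorem~\textup{\ref{thm:class}} and not conformally flat. Then
there are exactly $\tau(M)$ isolated fixed points, all positive. Every fixed
surface has positive self-intersection, and these numbers sum to $\tau(M)$. In
particular, there are at most $\tau(M)$ fixed surfaces.
\end{cor}

\begin{proof}
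We are in case~(3). We have $k\geq1$, since for $k=0$ the metric is locally
$\mathcal H^3\times\R$, which is conformally flat. The circle bundle over a
cross-section of an end $e$ is the unit normal bundle of the corresponding
surface $S_e$. So $S_e\cdot S_e=-\Phi_e(V)/2\pi$, where the universal sign is
read off from $\CP^2$.

The harmonic function $V-1$ is positive, and is $O(\rho)$ by the maximum
principle. It has the same fluxes as $V$, so Lemma~\ref{l:flux} gives
$S_e\cdot S_e>0$. By Stokes' theorem, $\sum_eS_e\cdot S_e=k$. Finally, the
localization formula for the first Pontryagin number~\cite{BaCh} gives
$3\tau(M)=2k+\sum_eS_e\cdot S_e=3k$.
\end{proof}

Two fixed surfaces occur for LeBrun's scalar-flat K\"ahler metrics on blown-up
ruled surfaces~\cite{Le2}, taken with the reversed orientation. There $\Gamma$
is Fuchsian and the intersection form is indefinite.

\subsection{The role of the hypotheses}

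Compactness of the conformal completion is needed in Theorem~\ref{thm:main},
because of the local examples in~\cite{Bor}. Positive definiteness is needed
too: LeBrun and L.~Mason~\cite{LM} construct an infinite-dimensional family of
conformally compact Lorentzian Einstein--Weyl $3$-manifolds. In that signature
the integrand of Proposition~\ref{p:integral} has no sign. Finally,
Corollary~\ref{c:sc} fails for general circle actions, since D.~Joyce's toric
metrics on $k\CP^2$~\cite{Joy} are not all LeBrun metrics; see~\cite{HV}.

\begin{thebibliography}{99}
\bibitem{AHS} M.~F. Atiyah, N.~J. Hitchin and I.~M. Singer, \emph{Self-duality
in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London A \textbf{362}
(1978).
\bibitem{BaCh} P. Baum and J. Cheeger, \emph{Infinitesimal isometries and
Pontryagin numbers}, Topology \textbf{8} (1969).
\bibitem{Bor} A. Bor\'owka, \emph{Twistor construction of asymptotically
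hyperbolic Einstein--Weyl spaces}, Differential Geom. Appl. \textbf{35} (2014),
arXiv:1312.0122.
\bibitem{BC} A.~W. Bor\'owka and D.~M.~J. Calderbank, \emph{Projective geometry
and the quaternionic Feix--Kaledin construction}, arXiv:1512.07625.
\bibitem{Cal} D.~M.~J. Calderbank, \emph{The Faraday $2$-form in Einstein--Weyl
geometry}, Math. Scand. \textbf{89} (2001).
\bibitem{Gau} P. Gauduchon, \emph{La $1$-forme de torsion d'une vari\'et\'e
hermitienne compacte}, Math. Ann. \textbf{267} (1984).
\bibitem{GT} D. Gilbarg and N.~S. Trudinger, \emph{Elliptic Partial Differential
Equations of Second Order}, second edition, Springer, 1983.
\bibitem{Hit} N.~J. Hitchin, \emph{Complex manifolds and Einstein's equations},
in Twistor Geometry and Non-linear Systems, Lecture Notes in Math. \textbf{970},
Springer, 1982, 73--99.
\bibitem{HV} N. Honda and J.~A. Viaclovsky, \emph{Toric LeBrun metrics and Joyce
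metrics}, arXiv:1208.2065.
\bibitem{JT} P.~E. Jones and K.~P. Tod, \emph{Minitwistor spaces and
Einstein--Weyl spaces}, Classical Quantum Gravity \textbf{2} (1985).
\bibitem{Joy} D.~D. Joyce, \emph{Explicit construction of self-dual
$4$-manifolds}, Duke Math. J. \textbf{77} (1995), 519--552.
\bibitem{Le1} C. LeBrun, \emph{Explicit self-dual metrics on
$\CP_2\#\cdots\#\CP_2$}, J. Differential Geom. \textbf{34} (1991), 223--253.
\bibitem{Le2} C. LeBrun, \emph{Scalar-flat K\"ahler metrics on blown-up ruled
surfaces}, J. Reine Angew. Math. \textbf{420} (1991).
\bibitem{Le3} C. LeBrun, \emph{Self-dual manifolds and hyperbolic geometry}, in
Einstein Metrics and Yang--Mills Connections (Sanda, 1990), Lecture Notes in
Pure and Appl. Math. \textbf{145}, Dekker, 1993, 99--131.
\bibitem{LM} C. LeBrun and L.~J. Mason, \emph{The Einstein--Weyl equations,
scattering maps, and holomorphic disks}, Math. Res. Lett. \textbf{16} (2009).
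\bibitem{Fer} J. Lelong-Ferrand, \emph{Geometrical interpretations of scalar
curvature and regularity of conformal homeomorphisms}, in Differential Geometry
and Relativity, Reidel, 1976.
\bibitem{PT} H. Pedersen and K.~P. Tod, \emph{Three-dimensional Einstein--Weyl
geometry}, Adv. Math. \textbf{97} (1993).
\bibitem{Tau} C.~H. Taubes, \emph{The existence of anti-self-dual conformal
structures}, J. Differential Geom. \textbf{36} (1992).
\bibitem{Tod} K.~P. Tod, \emph{Compact $3$-dimensional Einstein--Weyl
structures}, J. London Math. Soc. \textbf{45} (1992).
\end{thebibliography}
\end{document}
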